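\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\sH}{\mathsf H}
\newcommand{\sV}{\mathsf V}
\newcommand{\sW}{\mathsf W}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Non-uniqueness for the inhomogeneous NLS]{Non-uniqueness for the inhomogeneous nonlinear Schr\"odinger equation on compact three-dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every compact three-dimensional manifold carries a smooth metric for which the defocusing NLS of any power $3<p\le5$, with a small forcing term in $L^1_tH^1_x$, can have two distinct solutions in $C_tH^1_x$ with zero initial data. More generally, for $3\le p\le 5$, uniqueness fails in $H^s$ for all $s$ below the exponent $\frac32-\frac1{p-1}$ in the well-posedness theorem of Burq, G\'erard and Tzvetkov, and it holds above this exponent.
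\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected Riemannian manifold of dimension three without boundary, and put $P=\sqrt{-\Delta_g}$. We study the inhomogeneous defocusing equation
\begin{equation}\label{nls}
i\partial_tu+\Delta_gu=|u|^{p-1}u+F,\qquad u(x,0)=0,\qquad 3\le p\le5 .
\end{equation}
By an \emph{$H^s$ solution} we mean a function $u\in C([0,1];H^s(M))$ which is locally bounded on $M\times(0,1]$ and satisfies the equation there in the sense of distributions.

Burq, G\'erard and Tzvetkov \cite{BGT04} proved that if $f$ has $P$-spectrum in $[\la/2,2\la]$, then
\begin{equation}\label{bgt}
\|e^{it\Delta_g}f\|_{L^r_tL^q_x(M\times[0,\la^{-1}])}\lesssim\|f\|_{L^2(M)},\qquad \tfrac2r+\tfrac3q=\tfrac32,\quad r\ge2 .
\end{equation}
Adding up $\la$ such intervals costs $1/r$ derivatives. The resulting estimate gives local well-posedness in $H^s$ for
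\begin{equation}\label{sp}
s>s_p:=\tfrac32-\tfrac1{p-1},
\end{equation}
whereas the scaling exponent is $\frac32-\frac2{p-1}$. For the cubic equation $s_p=1$, and it is shown in \cite{BGT04} that finite energy solutions are still unique. If $p>3$, the energy space lies below the range \eqref{sp}.

On special manifolds one can do better. Subquintic equations are globally well-posed in $H^1$ on $\mathbb T^3$ by Bourgain \cite{Bo}, and on $S^3$ and $S^2\times S^1$ by Burq, G\'erard and Tzvetkov \cite{BGT05}, who conjectured that the same is true on every compact three-dimensional manifold. In that generality one has global weak solutions and weak--strong uniqueness; see \cite{CLSZ}. For nonpositive curvature, Huang and Sogge \cite{HS}, following \cite{BHS}, extended \eqref{bgt} to intervals of length $\la^{-1}\log\la$. Huang and Quinn \cite{HQ} proved the inhomogeneous version and used it to improve the growth bounds of Planchon, Tzvetkov and Visciglia \cite{PTV}. These logarithmic gains do not change the exponent $s_p$.

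Our main result is that, on general manifolds, $s_p$ is the exact threshold for uniqueness in \eqref{nls}.

\begin{theorem}\label{main}
Every compact connected three-dimensional manifold has a smooth metric $g$ with the following property. For all $3\le p\le5$ and $0\le s<s_p$ there are forcing terms $F$, of arbitrarily small norm in $L^1([0,1];H^s(M))$, for which \eqref{nls} has two distinct $H^s$ solutions. In particular, if $3<p\le5$, uniqueness fails in $C([0,1];H^1(M))$ with $F\in L^1_tH^1_x$.
\end{theorem}

Both solutions belong to $C((0,1];H^2)$, and both have $|u|^{p-1}u\in L^1_tH^s_x$, so they satisfy Duhamel's formula in $H^s$. The converse is a routine consequence of \eqref{bgt}.

\begin{proposition}\label{uniq}
For any smooth metric, if $s_p<s\le2$ and $F\in L^1([0,1];H^s)$, then \eqref{nls} has at most one $H^s$ solution.
\end{proposition}

Thus no well-posedness theory in the energy space which allows forcing in $L^1_tH^1_x$ can hold on all compact three-dimensional manifolds for any $3<p\le 5$. This contrasts with $\R^3$, where subquintic equations have unconditional uniqueness in $H^1$ \cite{Kato}. Our proof needs the forcing term, and it does not decide uniqueness for $F=0$. We also do not treat $s=s_p$.

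Theorem~\ref{main} is a consequence of the next two results. Let $\{e_i\}$ be a real orthonormal basis with $Pe_i=\la_ie_i$, and put $N_j=2^{j^2}$. We say that $g$ is \emph{refocusing} if there are a constant $C_*$ and a sequence $\epsilon_j\to0$ such that, for all large $j$ and $N=N_j$, some $\Omega\in[N^{1-\epsilon_j},N]$ and $y\in M$ satisfy
\begin{equation}\label{R}
\sum_{i\in\mathcal I}|e_i(y)|^2\ge N^{3-\epsilon_j},\qquad
\mathcal I=\{i:\ \la_i\le C_*N,\ \operatorname{dist}(\la_i^2,\Omega\Z)\le N^{\epsilon_j}\}.
\end{equation}
Such a metric has a wave of frequency $N$ which returns to $y$, with nearly maximal height, at time intervals $2\pi/\Omega$.

\begin{theorem}\label{crit}
The conclusion of Theorem~\ref{main} holds for every refocusing metric.
\end{theorem}

\begin{theorem}\label{geom}
Every compact three-dimensional manifold has a smooth refocusing metric.
\end{theorem}

Let us describe the ideas. The use of a force to turn an instability into non-uniqueness is due to Vishik \cite{V} for the Euler equations, and was carried over to the Navier--Stokes equations by Albritton, Bru\'e and Colombo \cite{ABC}. Their instabilities are self-similar. Our equation is subcritical for $p<5$, and we instead pass a small difference of solutions from high to low frequencies, as in the inverse cascades of Christ \cite{C}, Palasek \cite{Pa} and Coiculescu and Palasek \cite{CP}. At each frequency the difference is amplified by a train of extremizers of a Strichartz inequality. The difficulty is that \eqref{R} says nothing about the rest of the spectrum. We overcome it by averaging over the waiting times in the train, and by using that an extremizer has Morse index one, a fact familiar from the theory of ground states \cite{MW}.

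For Theorem~\ref{geom} we use reflection at the top of a potential barrier, in the regime studied by Colin de Verdi\`ere and Parisse \cite{CdVP}. A chain of barriers acts like a dispersion compensating filter in optics, and moves many quasi-eigenvalues onto an arithmetic progression. A Zoll metric then serves as a lens which focuses the quasimodes at a point. It was known that stable closed geodesics can destroy the uniform continuity of the flow, even in $H^1(S^6)$ \cite{BGT02}, but that mechanism is too weak to reach the energy space in dimension three.

Sections 2--4 contain the proof of Theorem~\ref{crit}. In Section 2 we reduce it to a statement about the linearized equation. The instability is proved in Section 3, and in Section 4 we show how to excite it. Section 5 constructs the quasimodes, and Section 6 adds the lens and proves Theorem~\ref{geom}. Proposition~\ref{uniq} is proved in Section 7.

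\section{Initial Reductions for the proof of Theorem~\ref{crit}}

In Sections 2--4 the metric is refocusing and $N=N_j$, and $o(1)$ refers to $j\to\infty$. We write $\|\cdot\|$ for the $L^2(M)$ norm and $\langle f,g\rangle=\Re\int_Mf\bar g$. Operators are real-linear, and adjoints are taken for this inner product. We may assume $\frac12\le s<s_p$, and we set
\[
\sigma=(s_p-s)/50,\qquad \cN(u)=|u|^{p-1}u .
\]
The map $\cN$ is $C^3$, and we shall use the Moser estimate $\|\cN(u)\|_{H^s}\lesssim\|u\|_\infty^{p-1}\|u\|_{H^s}$.

Any function $U$ solves the equation in \eqref{nls} with $F=(i\partial_t+\Delta_g)U-\cN(U)$. The norm of this force is at most
\[
[U]=\|(i\partial_t+\Delta_g)U\|_{L^1_tH^s_x}+\|\cN(U)\|_{L^1_tH^s_x}.
\]
The function $U+w$ solves the same equation if
\begin{equation}\label{diff}
i\partial_tw+\Delta_gw=\cN(U+w)-\cN(U).
\end{equation}
The linearization of \eqref{diff} is
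\begin{equation}\label{lin}
i\partial_tw+\Delta_gw=\cN'(U)w=\tfrac{p+1}2|U|^{p-1}w+\tfrac{p-1}2|U|^{p-3}U^2\bar w .
\end{equation}
For both equations $\|w\|$ is constant while $U=0$. Solutions of \eqref{diff} satisfy
\begin{equation}\label{gron}
\bigl|\tfrac d{dt}\log\|w\|\bigr|\lesssim\|U\|_\infty^{p-1}+\|w\|_\infty^{p-1},
\end{equation}
and solutions of \eqref{lin} satisfy this without the last term. Note also that replacing $U$ by $e^{i\theta}U$ conjugates the propagator of \eqref{lin} by $e^{i\theta}$.

A \emph{pulse} is a smooth function $U$, supported in a time interval of length at most $N^{-\sigma}$, with $\int\|U\|_\infty^{p-1}dt\le N^{-\sigma}$. A \emph{control} is a finite sum of pulses with disjoint time intervals. The following proposition is proved in Sections 3 and 4.

\begin{proposition}\label{amp}
There is an absolute constant $C_1$ such that the following holds for every $A$ and all large $j$. If $\|f\|_{H^1}\le N^A\|f\|$, there is a control $U$, supported in $0<t<3N^{-8\sigma}$, with
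\begin{equation}\label{ctl}
\|U\|_{C^4_{x,t}}\le N^{C_1},\qquad [U]\le N^{-15\sigma},\qquad \int\|U\|_\infty^{p-1}dt\le N^{10\sigma},
\end{equation}
for which the solution of \eqref{lin} with $w(0)=f$ satisfies
\[
\|w(3N^{-8\sigma})\|\ge\exp\bigl(\tfrac23N^{9\sigma}\bigr)\|f\| .
\]
\end{proposition}

For smooth $U$, equation \eqref{diff} is locally solvable in $H^3$, and the solution continues while its $H^3$ norm is bounded. We need to control this norm without an exponential loss. The proof of the next lemma is given at the end of the section.

\begin{lemma}\label{H3}
Let $w\in C(I;H^3)$ solve \eqref{diff} on an interval $I$ of length at most one with left endpoint $a$, and suppose $\|w\|_{H^3}\le1$ on $I$. Let $B(t)$ be $2$ plus the supremum over $M$ of the space-time derivatives of $U$ of order at most four at time $t$. Then, with $C_0$ depending only on $(M,g)$ and $p$,
\[
\sup_I\|w\|_{H^3}\le C_0\|w(a)\|_{H^3}+\sup_I B(t)^{C_0}\|w(t)\| .
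\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{crit}]
Put
\[
\rho_j=\exp(-N_j^{11\sigma}),\qquad t_j=\sum_{i\ge j}N_i^{-4\sigma},\qquad I_j=[t_{j+1},t_j].
\]
Fix a large $j_0$ and let $J\ge j_0$. At time $t_{J+1}$ let $w$ be a constant function of norm $\rho_{J+1}$. We construct controls supported in the interiors of $I_J,I_{J-1},\dots,I_{j_0}$, in that order, so that on $I_j$
\begin{equation}\label{slot}
\|U\|_{C^4}\le N_j^{C_1},\qquad [U]\le N_j^{-\sigma},\qquad \|w\|\le\rho_j^{1/2},\qquad \|w(t_j)\|\ge\rho_j .
\end{equation}

Suppose that we have reached $I_j$, and let $N=N_j$. We have $N_{j+1}=N^{1+o(1)}$, and $N_i^C\rho_i^{1/2}\le\rho_{j+1}$ for $i\ge j+2$ and any fixed $C$. Hence, as long as the first and third bounds in \eqref{slot} persist, Lemma~\ref{H3} and a continuity argument give
\begin{equation}\label{poly}
\|w(t)\|_{H^3}\le N^{A}\max_{t'\le t}\|w(t')\|\le\rho_j^{1/3},\qquad t\in I_j .
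\end{equation}
Here $A$ depends only on $C_0$ and $C_1$.

Call a time $\tau$ \emph{good} if it is not interior to a pulse and $\|w(t')\|\le2\|w(\tau)\|$ for all $t'\le\tau$. The initial time is good, and we may assume inductively that $t_{j+1}$ is good. Suppose that $\tau\in I_j$ is good and $\|w(\tau)\|<\rho_j$. By \eqref{poly} we can apply Proposition~\ref{amp} to $w(\tau)$, with $A+1$ in place of $A$, and we run the resulting control from time $\tau$. By \eqref{gron} and \eqref{ctl}, during this control
\[
\|w\|\le e^{CN^{10\sigma}}\|w(\tau)\|\le\rho_j^{1/2},
\]
so \eqref{poly} persists. The right sides of \eqref{diff} and \eqref{lin} differ by $O(N^C|w|^2)$. By Duhamel's formula, $w$ therefore differs from the solution of \eqref{lin} by at most
\[
e^{CN^{10\sigma}}\rho_j^{1/3}\|w(\tau)\|\le\|w(\tau)\| .
\]
Thus $\|w\|$ grows by a factor of at least $\exp(\frac12N^{9\sigma})$. We keep the control only up to the end $\tau'$ of the pulse after which $\|w\|$ is largest. By \eqref{gron} the norm changes by a factor $1+o(1)$ within a pulse. Hence $\tau'$ is good, and $\|w(\tau')\|\ge\exp(\frac12N^{9\sigma})\|w(\tau)\|$.

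We repeat this until $\|w\|\ge\rho_j$, and put $U=0$ on the rest of $I_j$. Since $\|w(t_{j+1})\|\ge\rho_{j+1}$, at most $2N_{j+1}^{11\sigma}N^{-9\sigma}+1\le N^{3\sigma}$ repetitions are needed. They take time at most $3N^{-5\sigma}<|I_j|$, and they contribute at most $N^{-12\sigma}$ to $[U]$. This proves \eqref{slot}, and $t_j$ is good. On $[t_{j_0},1]$ we take $U=0$. There $\|w\|$ is constant, and Lemma~\ref{H3} keeps $w$ small in $H^3$.

Now let $J\to\infty$. By \eqref{slot}, \eqref{poly} and the Arzel\`a--Ascoli theorem, along a subsequence the controls converge in $C^3$ and the solutions converge in $C_tH^2_x$, locally in $t\in(0,1]$. The limits $U,w$ satisfy \eqref{diff} and \eqref{slot}, with the $C^4$ norm replaced by the $C^3$ norm. Consequently $F=(i\partial_t+\Delta_g)U-\cN(U)$ has norm at most $\sum_{j\ge j_0}N_j^{-\sigma}$ in $L^1_tH^s_x$. Since $U(t_{j+1})=0$, on $I_j$ we have $\|U\|_{H^s}\le N_j^{-\sigma}$, and also $\|w\|_{H^2}\le\rho_j^{1/3}$. So $U$ and $U+w$ are $H^s$ solutions of \eqref{nls}. They are distinct because $\|w(t_{j_0})\|\ge\rho_{j_0}$. Finally, $\|\cN(U+w)-\cN(U)\|_{H^2}\le N_j^C\rho_j^{1/3}$ on $I_j$, so both nonlinear terms are in $L^1_tH^s_x$.
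\end{proof}

\begin{proof}[Proof of Lemma~\ref{H3}]
Let $X=\|w\|_{H^3}$ and $z=\partial_tw$. Then $i\partial_tz=P^2z+\mathcal Vz+f$, where
\[
\mathcal V=\cN'(U+w),\qquad f=(\cN'(U+w)-\cN'(U))\partial_tU .
\]
Since $\mathcal V$ is symmetric, the energy $\mathcal E=\|\nabla z\|^2+\langle\mathcal Vz,z\rangle+2\langle f,z\rangle$ satisfies
\[
\mathcal E'=\langle(\partial_t\mathcal V)z,z\rangle+2\langle\partial_tf,z\rangle .
\]
This identity is justified by the usual spectral regularization, because $z\in C_tH^1_x$ and $\mathcal V$ is Lipschitz in $x$. As $\cN$ is $C^3$, we have $|\partial_t\mathcal V|\le B^C(1+|z|)$ and $|\partial_tf|\le B^C(|w|+|z|)$. The equation and interpolation give
\[
\|\cN(U+w)-\cN(U)\|_{H^1}\le B^C\|w\|^{2/3}X^{1/3},\qquad \|z\|\le B^C\|w\|^{1/3}X^{2/3},
\]
and $\|z\|_{H^1}\le B^CX$. Using $\|z\|_3^3\lesssim\|z\|^{3/2}\|z\|_{H^1}^{3/2}$ and $\|w\|\le X\le1$, we obtain
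\[
|\mathcal E'|+\bigl|\mathcal E-\|\nabla\Delta_gw\|^2\bigr|\le B^C\|w\|^{1/2}X^{3/2}.
\]
Therefore
\[
\sup X^2\lesssim X(a)^2+\bigl(\sup B^{2C}\|w\|\bigr)^{1/2}(\sup X)^{3/2},
\]
and the lemma follows from Young's inequality.
\end{proof}

\section{Instability Estimate}

In this section we prove Proposition~\ref{amp} for data having a component along one particular vector.

\begin{proposition}\label{inst}
For large $j$ there is a unit vector $\psi$, with $\|\mathbf 1_{P\le N^2}\psi\|\ge\frac12$, such that the following holds. For every $f\in L^2$ there is a control $U$, supported in $0<t<N^{-8\sigma}$, with
\[
\|U\|_{C^4}\le N^{C_1},\qquad [U]\le N^{-16\sigma},\qquad \int\|U\|_\infty^{p-1}dt\le\tfrac12N^{10\sigma},
\]
for which the solution of \eqref{lin} with $w(0)=f$ satisfies $\|w(N^{-8\sigma})\|\ge e^{N^{9\sigma}}|\langle f,\psi\rangle|$.
\end{proposition}

Let $\Omega$ be as in \eqref{R}, and set
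\[
T=2\pi/\Omega,\qquad R=N^\sigma,\qquad \e=N^{-4\sigma},\qquad q=p+1,\qquad c=\tfrac{p+1}{p-1}.
\]
Choose $T_1\in T\Z$ with $T_1\approx N^{-38\sigma}$. Fix $\chi\in C_0^\infty((0,1))$ with $0\le\chi\le1$ and $\chi=1$ on $[\frac14,\frac34]$. Define
\[
S(f)=\int_0^{T_1}\chi(t/T_1)^{p-1}\|e^{it\Delta_g}f\|_q^q\,dt,\qquad S_0=T_1N^{(p-1)s_p}=T_1N^{3q/2-4}.
\]

\subsection*{An extremal problem}
If $f$ has frequency $\approx\la$, then \eqref{bgt} and Bernstein's inequality give
\begin{equation}\label{univ}
\|e^{it\Delta_g}f\|_{L^r_tL^m_x(M\times[0,T_1])}\lesssim(1+T_1\la)^{1/r}\la^{\frac32-\frac3m-\frac2r}\|f\|
\end{equation}
for $(r,m)=(q,q)$ and for $(r,m)=(p-1,\infty)$. Since $\frac32-\frac4q<1$, summing over dyadic $\la$ yields
\begin{equation}\label{upper}
S(f)\lesssim S_0\bigl(\|f\|^2+N^{-2}\|Pf\|^2\bigr)^{q/2}.
\end{equation}
To see that this is nearly sharp, let $f_0$ be $\sum_{i\in\mathcal I}e_i(y)e_i$, normalized in $L^2$. If $t\in[0,T_1]$ is within a small multiple of $N^{-2}$ of $T\Z$, then all the phases $t\la_i^2$, $i\in\mathcal I$, are close to $2\pi\Z$. So $|e^{it\Delta_g}f_0(y)|\ge N^{3/2-o(1)}$ by \eqref{R}. Bernstein's inequality then gives
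\begin{equation}\label{lower}
S(f_0)\ge (T_1/T)\,N^{-2}N^{-3}N^{3q/2-o(1)}\ge S_0N^{-o(1)} .
\end{equation}

Write each $E\ge0$ as $E=E_0+D$ with $E_0\in\Omega\Z$, $E_0\ge0$ and $|D|\le\Omega/2$. We regard functions of $E$ as functions of the operator $P^2$. For $\Lambda>0$ define
\[
\Phi=\Bigl(\frac{1-e^{-iTE}}{\Lambda T}\Bigr)^{1/2},\qquad\Gamma=\Re\Phi,\qquad\cQ=1+\frac E{N^2}+\Gamma .
\]
We use the principal branch, so $\Gamma\approx|\Phi|\approx(|D|/\Lambda)^{1/2}$. Let $\Pi_0$ be the spectral projection onto $\{\cQ\le R\}$, which has finite rank, and let $\Pi_1=I-\Pi_0$. Let $S_*(\Lambda)$ be the maximum of $S(f)$ subject to $f=\Pi_0f$ and $\langle\cQ f,f\rangle=1$, and let $\phi$ be a maximizer.

By \eqref{upper} and \eqref{lower}, $S_*(\Lambda)=S_0N^{o(1)}$ for $N^{24\sigma}\le\Lambda\le N^{25\sigma}$. Replacing $\Lambda$ by $4\Lambda$ halves $\Gamma$ and enlarges the range of $\Pi_0$. Hence
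\[
S_*(4\Lambda)\ge\bigl(1-\tfrac12\langle\Gamma\phi,\phi\rangle\bigr)^{-q/2}S_*(\Lambda).
\]
The range of $\Lambda$ contains $\approx\log N$ such steps. We can therefore fix $\Lambda\in[N^{24\sigma},N^{25\sigma}]$ so that
\begin{equation}\label{small}
\langle\Gamma\phi,\phi\rangle=o(1).
\end{equation}
From now on $S_*=S_*(\Lambda)$.

The Hessian of $S/q$ at $\phi$ is the nonnegative symmetric operator
\[
\sH=\int_0^{T_1}\chi(t/T_1)^{p-1}e^{-it\Delta_g}\cN'(e^{it\Delta_g}\phi)e^{it\Delta_g}\,dt=\sV+\sW .
\]
Here $\sV$ and $\sW$ are the complex-linear and antilinear parts, as in \eqref{lin}. The Euler--Lagrange equation says that
\begin{equation}\label{EL}
\Pi_0\sV\phi=\tfrac{p+1}2S_*\cQ\phi,\qquad\Pi_0\sW\phi=\tfrac{p-1}2S_*\cQ\phi .
\end{equation}
For $w=\Pi_0w$, H\"older's inequality and maximality give
\begin{equation}\label{Hbd}
\langle\sH w,w\rangle\le pS_*\langle\cQ w,w\rangle .
\end{equation}
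If in addition $\langle w,\cQ\phi\rangle=0$, the second order condition at the maximum improves this to $\langle\sH w,w\rangle\le S_*\langle\cQ w,w\rangle$. Since $\langle\sW w,w\rangle\le c^{-1}\langle\sV w,w\rangle$, we conclude that
\begin{equation}\label{gap}
\langle\sW w,w\rangle\le\tfrac1p\cdot\tfrac{p-1}2S_*\langle\cQ w,w\rangle\quad\text{if } w=\Pi_0w\text{ and }\langle w,\cQ\phi\rangle=0 .
\end{equation}
The factor $1/p$ which separates \eqref{gap} from \eqref{EL} is what drives the argument.

For $\theta\in[\frac12,\frac32]$ define
\[
\mu=\frac{2\theta}{(p-1)S_*},\qquad \alpha^{p-1}=\e\mu,\qquad U_0=\alpha\,\chi(t/T_1)\,e^{it\Delta_g}\phi .
\]
We have $\|\phi\|\le1$ and $\|P\phi\|\le N$, and $\phi$ has frequencies at most $NR^{1/2}$. By \eqref{univ} and $p\le5$,
\begin{equation}\label{pulse}
\int\|U_0\|_\infty^{p-1}dt\le\e\mu S_0R^{(p-3)/4}N^{o(1)}\le\e R^{2/3}.
\end{equation}
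Also $\alpha\lesssim N^{19\sigma-s_p}$ and $\|\phi\|_{H^s}\lesssim N^sR^{1/8}$. Thus $U_0$ is a pulse, with $[U_0]\le N^{-30\sigma}$ and $\|U_0\|_{C^4}\le N^{C_1}$ for an absolute constant $C_1$. Let $\cM$ be the propagator of \eqref{lin} over $[0,T_1]$ with $U=U_0$. By Duhamel's formula and \eqref{pulse}, in operator norm,
\begin{equation}\label{born}
\cM=e^{iT_1\Delta_g}\bigl(I-i\e\mu\sH+O(\e^2R^{4/3})\bigr),\qquad\mu\|\sH\|\lesssim R^{2/3}.
\end{equation}

\subsection*{Averaging over waiting times}
Put
\[
Y=(1-ic)(1+E/N^2)+\Phi ,
\]
so that $\Re Y=\cQ$ and $|Y|\lesssim\cQ$.

\begin{lemma}\label{wait}
There is a positive measure $\nu$ on $[0,T+R^2/\Lambda]$, of mass at most one, such that $K=e^{ic\e}\int e^{it\Delta_g}\,d\nu(t)$ satisfies
\[
Ke^{iT_1\Delta_g}=e^{\e-\e Y}+O(\e/R)
\]
in operator norm.
\end{lemma}

\begin{proof}
Let $\tau$ have the Cauchy distribution with center $-c\e/N^2$ and scale $\e/N^2$. Let $\nu_1$ be the law of $\tau$ reduced modulo $T$ to $[0,T)$. Since $TE_0\in2\pi\Z$ and $E_0\ge0$,
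\[
\int e^{-itE}d\nu_1=e^{-\e(1-ic)E_0/N^2}+O(T|D|)=e^{-\e(1-ic)E/N^2}+O(T|D|).
\]
Next let $a=\e(\Lambda T)^{-1/2}$. The function $\exp(-a\sqrt{1-z})=\sum\pi_kz^k$ has nonnegative coefficients with sum one, because $1-\sqrt{1-z}$ has nonnegative coefficients. Evaluating at $z=1-1/k_0$ shows that $\sum_{k>k_0}\pi_k\le2ak_0^{-1/2}$. Take $k_0=R^2/(\Lambda T)$ and $\nu_2=\sum_{k\le k_0}\pi_k\delta_{kT}$. Then
\[
\int e^{-itE}d\nu_2=e^{-\e\Phi}+O(\e/R).
\]
Let $\nu=\nu_1*\nu_2$. As $e^{-iT_1E}=1+O(T_1|D|)$, the remaining error is bounded by a multiple of
\[
e^{-\e\Gamma}T_1|D|\lesssim e^{-\e\Gamma}T_1\Lambda\Gamma^2\lesssim T_1\Lambda\e^{-2}\lesssim\e/R . \qedhere
\]
\end{proof}

\begin{lemma}\label{eig}
For some $\theta\in[\frac12,\frac32]$ there is a unit vector $\psi$ with $(K\cM)^*\psi=e^\e\psi$ and $\|\Pi_0\psi\|\ge\frac12$.
\end{lemma}

\begin{proof}
Let $L=\e^{-1}(e^\e-K\cM)$. Write $w_k=\Pi_kw$ and
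\[
\|w\|_*^2=\langle\cQ w_0,w_0\rangle+R\|w_1\|^2 .
\]
By \eqref{born} and Lemma~\ref{wait},
\[
L=Z+i\mu e^{\e-\e Y}\sH+o(1),\qquad Z=\e^{-1}e^\e(1-e^{-\e Y}).
\]
Where $\cQ\le R$ we have $Z=Y+O(\e R^2)$ and $e^{\e-\e Y}=1+O(\e R)$. Where $\cQ>R$ we have $\Re Z\ge R/2$. Moreover, by \eqref{Hbd} and \eqref{born},
\[
\mu\langle\sH w_0,w_0\rangle\lesssim\|w\|_*^2,\qquad\mu\langle\sH w_1,w_1\rangle\lesssim R^{-1/3}\|w\|_*^2 .
\]
The Cauchy--Schwarz inequality for the form $\sH\ge0$ now gives
\begin{equation}\label{form}
\langle Lw,w'\rangle=\langle(Y+i\mu\sH)w_0,w_0'\rangle+\langle Zw_1,w_1'\rangle+o(1)\|w\|_*\|w'\|_* .
\end{equation}

Let $\psi_0=e^{-i\pi/4}\phi$ and $X=\{w:\langle w,\cQ\psi_0\rangle=0\}$, a closed real hyperplane. The operator $i\sV$ is skew and $i\sW$ is symmetric. If $w_0=e^{-i\pi/4}v$, then $\langle i\sW w_0,w_0\rangle=-\langle\sW v,v\rangle$. So \eqref{gap} and \eqref{form} imply, for $w\in X$,
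\begin{equation}\label{coer}
\langle Lw,w\rangle\ge(1-\tfrac\theta p)\langle\cQ w_0,w_0\rangle+\tfrac R2\|w_1\|^2-o(1)\|w\|_*^2\ge\tfrac13\|w\|_*^2 .
\end{equation}
On the other hand, \eqref{EL} gives
\[
\Pi_0(i\mu\sH)\psi_0=-\theta(1-ic)\cQ\psi_0,\qquad\Pi_0(i\mu\sH)^*\psi_0=-\theta(1+ic)\cQ\psi_0 .
\]
We also have $Y=(1-ic)\cQ+O(\Gamma)$, and by \eqref{small} the last term contributes $o(1)\|w\|_*$ when it is paired with $\psi_0$ and $w_0$. Hence
\[
\langle L\psi_0,\psi_0\rangle=1-\theta+o(1),\qquad
|\langle L\psi_0,w\rangle|+|\langle Lw,\psi_0\rangle|\lesssim(|1-\theta|+o(1))\|w\|_* .
\]
By \eqref{coer} and the Lax--Milgram theorem there is a unique $x\in X$ with $\langle Lw,\psi_0+x\rangle=0$ for all $w\in X$. It depends continuously on $\theta$, and $\|x\|_*\lesssim|1-\theta|+o(1)$. Therefore
\[
\langle L\psi_0,\psi_0+x\rangle=1-\theta+O(|1-\theta|^2)+o(1),
\]
and this vanishes for some $\theta$ near $1$. For that $\theta$ we have $L^*(\psi_0+x)=0$. We let $\psi$ be $\psi_0+x$, normalized in $L^2$.

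Finally, $\|\cM\|\le1+O(\e R^{2/3})$, while $|K|\le1$ everywhere and $|K|\le1-\e R/2$ where $\cQ>R$. So $1\le\|\cM\|\,\|K^*\psi\|$ forces $\|\Pi_1\psi\|^2\lesssim R^{-1/3}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{inst}]
Let $n=\lceil N^{13\sigma}\rceil$. By Lemma~\ref{eig},
\[
\|(K\cM)^nf\|\ge e^{n\e}|\langle f,\psi\rangle| .
\]
The operator $(K\cM)^n$ is an integral, against a measure of mass at most one, of products
\[
(e^{ic\e}e^{i\tau_n\Delta_g}\cM)\cdots(e^{ic\e}e^{i\tau_1\Delta_g}\cM),\qquad0\le\tau_k\le T+R^2/\Lambda .
\]
So one of these products satisfies the same lower bound on $f$. Up to a constant of modulus one, it is the propagator of \eqref{lin} for a control made of $n$ copies of $U_0$, multiplied by suitable phases and separated by the waiting times $\tau_k$. The duration of this control is $O(N^{-9\sigma})$. The remaining bounds follow from those for $U_0$.
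\end{proof}

\section{Proof of Proposition~\ref{amp}}

It remains to give $f$ a component along $\psi$. We do this by passing through the constant eigenfunction. Normalize $\|f\|=1$. In this section constants may depend on $A$.

Since $\|f\|_{H^1}\le N^A$, Weyl's law shows that $|\int fe_i|\ge N^{-C}$ for some $i$ with $\la_i\le N^C$. Hence we can choose $h>0$, with $h^{p-1}$ equal to either $1$ or $1+e_i/(2\|e_i\|_\infty)$, so that
\[
\Bigl|\int h^{p-1}f\Bigr|\ge N^{-C},\qquad\|h\|_{C^4}\le N^C .
\]
Let $\cM_1$ be the propagator of \eqref{lin} over $[0,T_0]$ for the pulse $\alpha_0\chi(t/T_0)h$, and let $\cM_0=e^{iT_0\Delta_g}$. Put $a=(\cM_1-\cM_0)f$. Since $h$ is real, $\cN'(h)=h^{p-1}\mathcal D$, where $\mathcal Dz=p\Re z+i\Im z$. Duhamel's formula gives
\[
\int_Ma=-i\alpha_0^{p-1}\int_0^{T_0}\chi(t/T_0)^{p-1}\,\mathcal D\Bigl(\int_Mh^{p-1}e^{it\Delta_g}f\Bigr)dt+O\bigl((\alpha_0^{p-1}T_0)^2\bigr).
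\]
The inner integral is $\int h^{p-1}f+O(T_0N^C)$. Choose first $T_0\le N^{-2}$, and then $\alpha_0$, to be large negative powers of $N$. Then the pulse has $C^4$ norm at most one, $\|a\|\le1$, and $|\int a|\ge N^{-C}$.

Half of the norm of $\psi$ lies at frequencies at most $N^2$. So the same computation for the adjoint produces a second such pulse, with propagator $\cM_2$ over $[0,T_0]$, for which $b=(\cM_2-\cM_0)^*\psi$ satisfies $\|b\|\le1$ and $|\int b|\ge N^{-C}$.

The function $\varphi(z)=\int_M(e^{iz\Delta_g}a)\,\bar b$ is holomorphic for $\Im z<0$, continuous up to the real axis, and bounded by one. As $M$ is connected,
\[
\varphi(-iy)=\operatorname{vol}(M)^{-1}\int a\int\bar b+O(e^{-c_0y})
\]
for some $c_0>0$. Thus $|\varphi(-iy)|\ge N^{-C}$ for some $y\approx\log N$. The harmonic measure of $[0,N^{-8\sigma}]$ seen from $-iy$ is $\gtrsim N^{-8\sigma}/\log N$. Since $\log|\varphi|$ is subharmonic and nonpositive, there is $\tau\in[0,N^{-8\sigma}]$ with
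\[
|\varphi(\tau)|\ge\exp(-CN^{8\sigma}\log^2N).
\]
Choose $\omega\in\{1,i\}$ so that $|\langle e^{i\tau\Delta_g}a,\omega b\rangle|\ge\frac12|\varphi(\tau)|$. This inner product is an alternating sum of the four numbers
\[
\bigl\langle(\omega\cM_l\omega^{-1})e^{i\tau\Delta_g}\cM_kf,\ \omega\psi\bigr\rangle,\qquad k\in\{0,1\},\quad l\in\{0,2\}.
\]
So a control with at most two pulses, lasting at most $2N^{-8\sigma}$, takes $f$ to a function $f'$ with $|\langle f',\omega\psi\rangle|\ge\frac18|\varphi(\tau)|$. We follow it by $\omega$ times the control that Proposition~\ref{inst} provides for $\omega^{-1}f'$. The total gain is at least
\[
\exp\bigl(N^{9\sigma}-CN^{8\sigma}\log^2N\bigr).
\]
The two extra pulses have $C^4$ norm at most one and length at most $N^{-2}$. Hence \eqref{ctl} holds with $C_1$ independent of $A$. This proves Proposition~\ref{amp}, and with it Theorem~\ref{crit}. \qed

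\section{Quasimodes on a Warped Product}

We now turn to Theorem~\ref{geom}. Sections 5 and 6 are independent of Sections 2--4, and some letters are reused. Fix a large odd integer $n_0$, on which constants may depend, and put
\[
c_j=(n_0-2^{-j})^{-1},\qquad V_j=c_j^{-2},\qquad x_j=1-1/j .
\]
We consider metrics $dx^2+V(x)^{-1}g_{S^2}$ on $-\pi<x\le2$, with $V=1/\sin^2x$ for $x\le-2/n_0$. This first part is the unit three-sphere with a small cap about the south pole removed, and $-x$ is the distance to that pole. Let $Y_k$ be the $L^2$-normalized zonal harmonic of degree $k$ on $S^2$, and let $\kappa=k+\frac12$. Then
\begin{equation}\label{sep}
(\Delta+E)(V^{1/2}wY_k)=V^{1/2}\bigl(w''+(E-\kappa^2V+V_*)w\bigr)Y_k,
\end{equation}
where $V_*=V/4-V^{1/2}(V^{-1/2})''$ is bounded on $[-1,2]$.

\begin{proposition}\label{oned}
There are a smooth positive $V$ as above and a sequence $\delta_j\to0$, with $\delta_j\ge1/j$, such that the following holds for large $j$, $N=N_j$ and $\delta=\delta_j$. There are $\Omega\in[N^{1-5\delta},N]$ and a set $\mathcal K\subset[N,2N]\cap2^j\Z$ with $\#\mathcal K\gtrsim N^{1-2\delta}$. For each $k\in\mathcal K$ there are a number
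\begin{equation}\label{Ek}
E_k\in\Omega\Z,\qquad E_k=\kappa^2V_j+O(N^{1-3\delta}),
\end{equation}
and a function $u^0_k=V^{1/2}wY_k$, vanishing for $x\ge x_{j+1}$, with
\begin{equation}\label{qm}
\|u_k^0\|_{L^2(x\ge-1)}\le N^\delta,\qquad\|(\Delta+E_k)u_k^0\|_{L^2}\le N^{5\delta}.
\end{equation}
For $x\le-2/n_0$ the function $u_k^0$ solves $(\Delta+E_k)u_k^0=0$ and is smooth at the north pole. For $-1\le x\le-2/n_0$,
\begin{equation}\label{wkb}
w=(N/\xi)^{1/2}(\cos\Theta+O(N^{-1})),\qquad w'=-(N\xi)^{1/2}(\sin\Theta+O(N^{-1})),
\end{equation}
where $\Theta'=\xi=(E_k-\kappa^2V)^{1/2}$.
\end{proposition}

\subsection*{The potential}
Fix a smooth even function $b$ with $b(y)=y^2/4$ near $0$, with $0<b\le1$ elsewhere, and with $b=1$ for $|y|\ge\frac12$. For given $N=N_j$ and $1/j\le\delta\le1/20$, put
\[
\eta=N^{-\delta},\qquad l=N^{-\delta^2}.
\]
On the first half of $[x_j,x_{j+1}]$, let $V$ rise from its previous value to $V_j-\eta$ along a fixed smooth profile, rescaled. On the second half let $V=V_j-\eta$, except on finitely many disjoint \emph{cells} $|x-x'|\le l$, on which
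\[
V=V_j-\eta\,b((x-x')/l).
\]
We begin this at some large index $j_0$. Between $-2/n_0$ and $x_{j_0}$ we interpolate monotonically, with $C^3$ bounds independent of $j_0$. For $x\ge1$ we put $V=n_0^2$.

The derivatives of order $r\ge 1$ on $[x_j,x_{j+1}]$ are $O_r(j^{2r}2^{-j}+N^{-\delta+r\delta^2})$. So $V$ is smooth whenever $\delta_j\to0$. Its $C^3$ norm on $[-1,2]$ is bounded independently of all choices. Also $V\le V_j-\eta$ from $x=-\pi/2$ up to the first cell of step $j$.

It is therefore enough to carry out step $j$ for each fixed $\delta$ and all $j\ge j(\delta)$, uniformly in the earlier choices. We can then let $\delta_j\to0$ slowly. In the rest of this section $\delta$ is fixed, and constants may depend on it.

\subsection*{The energies}
Let $Q$ be the power of two in $[N^\delta,2N^\delta)$, and let $m_0=N/Q$. We take
\[
k=Qm,\qquad m\in\Z,\quad m_0\le m\le(1+\eta)m_0 .
\]
Let $\Omega'\in[N^{1-5\delta},N^{1-4\delta}]$ be a product of consecutive primes $p_i$, starting from $2$. By Chebyshev's estimate these primes are $O(\log N)$. Choose integers $b_i$ with $\sum b_i/p_i\equiv1/\Omega'$ modulo $1$. With braces denoting the fractional part, set
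\[
\Xi(m)=\sum_i\Bigl\{\frac{b_ik(k+1)}{p_i}\Bigr\},\qquad\Omega=V_j\Omega',\qquad E=E_k=V_j\bigl(k(k+1)-\Omega'\Xi\bigr).
\]
Then $E\in\Omega\Z$. Moreover $E=\kappa^2V_j+\kappa e$ with $e=-V_j(\Omega'\Xi+\frac14)/\kappa$, so \eqref{Ek} holds.

The point of this choice is that $e$ has a short Fourier expansion. We write $\cT(\rho)$ for any function $\sum_\nu a_\nu e^{im\vartheta_\nu}$ of $m$, with real frequencies $\vartheta_\nu$, which has at most $(\log N)^C$ terms and satisfies $\sum|a_\nu|\le\rho(\log N)^C$. Real functions will be represented by real sums. We use the same notation for matrices, and we use the following rules, in which $\rho$ is a negative power of $N$.

Products satisfy $\cT(\rho)\cT(\rho')=\cT(\rho\rho')$. If $G$ is analytic near $0$, then
\[
G(\cT(\rho))=G(0)+\cT(\rho)+O(N^{-2}).
\]
If $X_\nu=\cT(\rho)$ uniformly, for at most $(\log N)^C$ values of $\nu$, then
\[
\prod_\nu(I+X_\nu)=I+\sum_\nu X_\nu+\cT(\rho^2)+O(N^{-2}).
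\]
The last two rules follow by truncating the expansions at a bounded order.

Each summand of $\Xi$ has period $p_i$, so $\Xi=\cT(1)$. Next, $y=(m-m_0)/m_0$ lies in $[0,\eta]$ and equals $2\eta\arcsin(\sin(y/2\eta))$. Truncating the series for $\arcsin$ after $O(\log N)$ terms gives $y=\cT(\eta)+O(N^{-2})$. Since $\kappa=N(1+y)+\frac12$, it follows that $e=\cT(\eta^4)+O(N^{-2})$.

\subsection*{Transfer matrices}
Where $V=V_j-\eta$, the local frequency is
\[
\xi=(\kappa^2\eta+\kappa e)^{1/2}=\kappa\sqrt\eta+\frac e{2\sqrt\eta}+O(N^{-1}).
\]
There we describe a real solution of $w''+(E-\kappa^2V)w=0$ by its \emph{state} $N^{-1/2}(\xi^{1/2}w,\xi^{-1/2}w')$. A flat piece of length $L$ acts on states by $R(\xi L)$, where
\[
R(\theta)=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix}.
\]

Given real numbers $\alpha,\vartheta,\phi$, choose $\phi'\in[0,2\pi)$ congruent to $\phi-\alpha/2$. Then choose $0\le L\le2\pi/(Q\sqrt\eta)\le l$ so that $Q(\alpha+\sqrt\eta L)\equiv\vartheta+\phi'/m_0$ modulo $2\pi$. Since $\kappa=Qm+\frac12$, we get
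\begin{equation}\label{tune}
\kappa\alpha+\xi L\equiv m\vartheta+\phi+\cT(\eta)+O(N^{-1})\pmod{2\pi}.
\end{equation}

On a cell put $x=x'+ly$ and $\Lambda=\kappa l\sqrt\eta$. The equation becomes
\[
w_{yy}+(\Lambda^2b(y)-\Lambda a)w=0,\qquad a=-le/\sqrt\eta .
\]
Near $y=0$ this is Weber's equation $w_{XX}+(X^2/4-a)w=0$ in the variable $X=\sqrt\Lambda\,y$. By \cite[\S12.14]{DLMF}, its solutions $W(a,\pm X)$ satisfy, as $X\to+\infty$ and uniformly for bounded $a$,
\[
W(a,X)=\sqrt{2\mathsf k/X}\,(\cos\omega+O(X^{-2})),\qquad W(a,-X)=\sqrt{2/(\mathsf kX)}\,(\sin\omega+O(X^{-2})),
\]
together with the differentiated formulas. Here
\[
\mathsf k=\sqrt{1+e^{2\pi a}}-e^{\pi a},\qquad\omega=\tfrac14X^2-a\log X+\tfrac\pi4+\tfrac12\arg\Gamma(\tfrac12+ia).
\]
Use these formulas up to a small fixed $|y|$, and the Liouville--Green approximation \cite[Chapter 6]{O} from there to $|y|=1$. The transfer matrix of the cell is then
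\begin{equation}\label{cell}
R(\Psi-\tfrac\pi2)\begin{pmatrix}\mathsf k^{-1}&0\\0&\mathsf k\end{pmatrix}R(\Psi)+O(\Lambda^{-1}),
\end{equation}
where, for a constant $c_b$ depending only on $b$,
\[
\Psi=\Lambda\int_0^1\sqrt b\,dy+\tfrac\pi4+\tfrac12\arg\Gamma(\tfrac12+ia)-\tfrac a2\log\Lambda+c_ba .
\]
Thus $\Psi=\kappa\alpha+\frac\pi4+\cT(\eta)+O(N^{-1})$ with $\alpha$ independent of $m$. Also $\mathsf k^{-1}=\mu+\cT(\eta)+O(N^{-2})$, where $\mu=1+\sqrt2$.

By \eqref{tune}, flat pieces on the two sides of the cell can cancel the rotations in \eqref{cell}. We conclude that each of the matrices
\begin{equation}\label{letters}
R(m\vartheta+\phi),\qquad B=\operatorname{diag}(\mu,\mu^{-1}),\qquad B^{-1}=R(\tfrac\pi2)BR(-\tfrac\pi2)
\end{equation}
is realized by a piece of potential of length $O(l)$, up to a factor $I+\cT(\eta)+O(N^{-1+3\delta})$.

Finally, let $w$ be the solution for which \eqref{sep} vanishes and $V^{1/2}wY_k$ is smooth at the north pole. There is a single, simple turning point, near that pole. The usual connection formula \cite[Chapter 11]{O} gives \eqref{wkb}, after normalization, with $\Theta$ equal to the integral of $\xi$ from the turning point, minus $\pi/4$. We continue $w$ to the beginning of the flat part of step $j$. On the way $V_j-V\ge\eta$, so the Liouville--Green error is $O(N^{-1}\eta^{-5/2})$. The final phase is $\kappa\mathcal S(V_j+e/\kappa)-\pi/4$, where $\mathcal S(v)=\int(v-V)_+^{1/2}dx$. Near $V_j$ we have $\mathcal S'=O(\eta^{-1/2})$ and $\mathcal S''=O(\eta^{-3/2})$. So this phase is
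\[
\kappa\mathcal S(V_j)-\tfrac\pi4+\cT(\eta)+O(N^{-1+3\delta}).
\]
By \eqref{tune}, one more flat piece brings the state to the form
\begin{equation}\label{state}
\rho\,(\zeta,1),\qquad\zeta=\cT(\eta),
\end{equation}
with $\rho=\rho(m)\approx1$, up to an error $O(N^{-1+3\delta})$.

\subsection*{Forcing decay}
The state \eqref{state} is close to the contracting direction of $B$. The next lemma lets us keep it there for all $m$ at once.

\begin{lemma}\label{round}
Given a state of the form \eqref{state}, there is a piece of potential, independent of $m$ and containing at most $(\log N)^C$ cells, which takes it to
\[
\rho'(\zeta',1)+O(\rho N^{-1+4\delta}),\qquad\zeta'=\cT(\eta),\quad\rho'\approx\eta^{1/10}\rho .
\]
All intermediate states are $O(\rho)$.
\end{lemma}

\begin{proof}
First apply $n$ copies of $B$, where $\mu^{2n}\approx\eta^{-1/5}$. Conjugation by $B^i$ with $i\le n$ enlarges an error by at most $\mu^{2n}$. The actual product is therefore
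\[
B^n\bigl(I+\cT(\eta^{4/5})+O(N^{-1+3\delta}\eta^{-1/5}\log N)\bigr).
\]
It takes the state to $\rho_1(\zeta_1+O(N^{-1+7\delta/2}),1)$, with $\rho_1\approx\eta^{1/10}\rho$ and $\zeta_1=\cT(\eta^{3/5})$.

To remove $\zeta_1$ we use the words
\[
G(\theta,\phi)=R(-\theta)B^{-1}R(\phi)BR(\theta),
\]
where $\theta$ is affine in $m$ and $\phi$ is a small constant. We have $G=I+\phi X(\theta)+\cT(\phi^2)$, where $X(\theta)=\cT(1)$ has upper right entry
\[
\mu^2\sin^2\theta+\mu^{-2}\cos^2\theta=3-2\sqrt2\cos2\theta .
\]
So $G(\theta+\frac\pi2,\phi)G(\theta,-\phi)$ adds $4\sqrt2\,\phi\cos2\theta$ to the slope $\zeta_1$, to first order. Write $\zeta_1=\sum a_\nu\cos(m\vartheta_\nu+\chi_\nu)$, and apply one such pair for each $\nu$, with
\[
2\theta=m\vartheta_\nu+\chi_\nu,\qquad\phi=-a_\nu/(4\sqrt2).
\]
The first order terms cancel $\zeta_1$ exactly. The higher order terms are $\cT(\eta^{6/5})$, and the errors in realizing \eqref{letters} contribute $\cT(\eta)$. The remaining errors are $O(N^{-1+4\delta})$.
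\end{proof}

\begin{proof}[Proof of Proposition~\ref{oned}]
Apply Lemma~\ref{round} $\lceil20/\delta\rceil$ times, each time restarting from the exact state $\rho'(\zeta',1)$. At the end the state is $O(N^{-2})$. The total length used is at most $l(\log N)^C$, which fits into the second half of $[x_j,x_{j+1}]$.

At each of the boundedly many restarts, the two solutions have states differing by $O(N^{-1+4\delta})$, and $V$ is constant on an adjacent interval of length $l/2$. We join the two solutions with a cutoff on that interval. This creates an $L^2$ error $O(l^{-1/2}N^{4\delta})$ in the equation. In the same way we cut off the last solution to zero.

Outside the cells $|w|\lesssim\eta^{-1/4}$ for $x\ge-1$. On a cell the formulas above give
\[
|w|\lesssim\eta^{-1/4}(|y|+\Lambda^{-1/2})^{-1/2}.
\]
Hence $\|w\|_{L^2(x\ge-1)}\le\eta^{-1/4}(\log N)^C$. This also bounds the term $V_*w$, which we dropped on the flat part and on the cells. So \eqref{qm} holds for large $j$.
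\end{proof}

\section{Proof of Theorem~\ref{geom}}

We now change the metric on the spherical part so that the quasimodes focus at the north pole, while leaving them essentially unchanged near the south pole.

\subsection*{The lens}
Let $\mathsf s$ and $\mathsf n$ be the south and north poles of $S^3$, and let $\varrho=-x$ be the round distance to $\mathsf s$. Let $\mathsf p$ be the point with $\varrho=\pi/2$ on the axis of the harmonics $Y_k$. We write $\theta$ for the polar angle on $S^2$ measured from this axis, and $r$ for the round distance to $\mathsf p$. If $h$ is a small smooth odd function vanishing near $\pm1$, then
\[
g_h=(1+h(\cos r))^2dr^2+\sin^2r\,g_{S^2}
\]
is a Zoll metric on $S^3$: all of its geodesics are closed with length $2\pi$ \cite[Chapter 4]{Be}.

Each great two-sphere through $\mathsf s$ and $\mathsf p$ is totally geodesic for $g_h$. On it use polar coordinates $(r,\phi)$ about $\mathsf p$, with $\mathsf s=(\frac\pi2,0)$ and $\mathsf n=(\frac\pi2,\pi)$. Consider the geodesic which leaves $\mathsf n$ into $\{r<\pi/2\}$ with $\sin^2r\,\dot\phi=b\in(0,1)$. By Clairaut's relation it next meets $\{r=\pi/2\}$, at the angle $\arccos b$, when $\phi\equiv\psi(b)$ modulo $2\pi$, where
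\begin{equation}\label{abel}
\frac{\psi(b)}b=2\int_{\arcsin b}^{\pi/2}\frac{h(\cos r)\,dr}{\sin r\sqrt{\sin^2r-b^2}}=\int_{b^2}^1\frac{h(\sqrt{1-u})}{u\sqrt{1-u}}\,\frac{du}{\sqrt{u-b^2}} .
\end{equation}

For $j\ge10$ let $I_j$ be the interval of length $1/(10j^2)$ centered at $\frac12+\frac1j$. Since $|c_j-n_0^{-1}|\le2^{-j}/n_0$, there is $\Psi\in C_0^\infty((\frac18,\frac12))$, with each $C^k$ norm $O_k(1/n_0)$, such that
\[
b\,\Psi(b^2)=\arcsin\bigl(c_j/\sqrt{1-b^2}\bigr),\qquad b\in I_j .
\]
Indeed, start from the right side with $c_j$ replaced by $1/n_0$, and correct it near each $I_j$ with a cutoff at scale $j^{-2}$. Define
\[
h(\sqrt{1-u})=-\frac{u\sqrt{1-u}}\pi\int_u^\infty\frac{\Psi'(v)\,dv}{\sqrt{v-u}},\qquad\tfrac18\le u\le1 .
\]
Cut this off smoothly to zero for $u\le\frac1{16}$, and extend $h$ to be odd. Abel's inversion formula and \eqref{abel} give $\psi(b)=b\Psi(b^2)$ for $b\in I_j$. The metric $g_h$ is round where $\varrho<\pi/4$, and it tends to the round metric $g_0$ in $C^\infty$ as $n_0\to\infty$.

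For $b\in I_j$, the geodesic above enters $\{\varrho<\pi/4\}$ as a great circle whose distance $\varrho_0$ from $\mathsf s$ satisfies $\sin\varrho_0=\sin\psi(b)\sqrt{1-b^2}=c_j$. Therefore, when it first crosses the collar $\mathcal C=\{\frac1{20}\le\varrho\le\frac1{10}\}$, it has
\begin{equation}\label{ray}
\dot\varrho=-\Sigma'(\varrho),\qquad\sin^2\varrho\,\dot\theta=\pm c_j,\qquad\text{where }\ \Sigma'(\varrho)=\bigl(1-c_j^2/\sin^2\varrho\bigr)^{1/2},
\end{equation}
and its velocity has no azimuthal component. There $\theta$ is close to $\arcsin b$, so it stays away from $0$ and $\pi$.

Remove $\{\varrho<2/n_0\}$ from $(S^3,g_h)$, and attach the part $x\ge-2/n_0$ of the warped product of Proposition~\ref{oned}. The result is a smooth metric on a closed ball. We embed this ball in $M$ and extend the metric in any way. This is our metric $g$.

\subsection*{Transplanting the quasimodes}
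Fix $k\in\mathcal K$, and put $E=E_k$ and $\la=\sqrt{E+1}$. By \eqref{Ek},
\begin{equation}\label{lam}
\la=\kappa/c_j+O(N^{-3\delta}).
\end{equation}
Since $2^j$ divides $k$ and $n_0$ is odd, $\la\in\Z+\frac12+o(1)$. So $|\sin\pi\la|\ge\frac12$.

Let $P_h=\sqrt{1-\Delta_{g_h}}$. The spectrum of $P_0$ consists of integers. By the cluster theorem for Zoll manifolds \cite{AW,CdV}, there is a constant $\gamma$, determined modulo $1$ by the Maslov index of the closed geodesics, such that each eigenvalue $\tau$ of $P_h$ is within $O(1/\tau)$ of $\Z+\gamma$. The index is constant along the family $g_{th}$, $0\le t\le1$, so we may take $\gamma=0$. Hence $P_h\sin\pi P_h$ is bounded on $L^2$. Define
\[
G_h=\frac1{\la\sin\pi\la}\int_0^\pi\cos(\la(\pi-t))\cos(tP_h)\,dt .
\]
Two integrations by parts give
\begin{equation}\label{green}
(\Delta_{g_h}+E)G_h=I-\frac{P_h\sin\pi P_h}{\la\sin\pi\la}.
\end{equation}
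In particular, $G_0$ is the inverse of $\Delta_{g_0}+E$.

Let $\chi(\varrho)$ increase from $0$ to $1$ across $\mathcal C$. On $S^3$ put
\[
f=(\Delta_{g_0}+E)(\chi u_k^0),\qquad v_k=G_hf .
\]
Then $f$ is supported in $\mathcal C$, and $\|f\|_{L^2}\lesssim N$ by \eqref{wkb}. So \eqref{green} gives
\begin{equation}\label{v}
\|v_k\|_{L^2}+\|(\Delta_{g_h}+E)v_k-f\|_{L^2}\lesssim1 .
\end{equation}
We claim that
\begin{equation}\label{same}
v_k=\chi u_k^0+O(N^{-\infty})\quad\text{in } C^2(\{\varrho\le\tfrac18\}).
\end{equation}
Indeed, $G_0f=\chi u_k^0$. For $t\le\frac25$ we have $\cos(tP_h)f=\cos(tP_0)f$ by finite propagation speed. If $n_0$ is large, no geodesic of either metric with length in $[\frac25,\pi]$ joins $\mathcal C$ to $\{\varrho\le\frac18\}$. For these $t$ both wave kernels are therefore smooth between the two sets. Finally, $\|f\|_{H^{-A}}\lesssim_AN^{1-A}$ for all $A$, because $f$ is a spherical harmonic of degree $k$ in the angular variable. This proves \eqref{same}.

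Let $\tilde\chi(\varrho)$ vanish for $\varrho\le\frac1{40}$ and equal $1$ for $\varrho\ge\frac1{20}$. On $M$ define $u_k=(1-\chi)u_k^0+\tilde\chi v_k$. The two terms $\pm f$ cancel in $(\Delta_g+E)u_k$. So \eqref{qm}, \eqref{v} and \eqref{same} give
\begin{equation}\label{uk}
\|u_k\|_{L^2(M)}\lesssim N^\delta,\qquad\|(\Delta_g+E_k)u_k\|_{L^2(M)}\lesssim N^{5\delta}.
\end{equation}

\subsection*{The size at the focus}
Let $(d,\omega)$ be geodesic polar coordinates for $g_h$ about $\mathsf n$, with volume density $J(d,\omega)$. For large $n_0$ they are valid for $d\le\pi-\frac1{100}$. Let $\mathfrak a(\omega)\ge0$ be supported in the directions with $b\in I_j$, with $\mathfrak a\le1$, $\|\mathfrak a\|_{C^2}\lesssim j^4$ and $\int\mathfrak a\gtrsim j^{-2}$. Consider the spherical wave
\[
Z=\zeta(d)\,\mathfrak a(\omega)J^{-1/2}e^{i\la d}.
\]
Here $\zeta$ is a cutoff equal to $1$ on $[2/N,\pi-\frac1{40}]$ and supported in $[1/N,\pi-\frac1{50}]$. The amplitude solves the transport equation, so
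\[
|(\Delta_{g_h}+E)Z|\lesssim j^4(d+N^{-1})^{-3}\quad\text{for } d\le\pi-\tfrac1{40}.
\]
For larger $d$ we have $v_k=O(N^{-\infty})$ by \eqref{same}. Green's formula and \eqref{v} then give
\begin{equation}\label{flux}
\Bigl|\int Zf\Bigr|\lesssim j^4\int_{\varrho\ge1/8}|u_k|\,(d+N^{-1})^{-3}+j^4 .
\end{equation}

Next we compute the left side. Away from $\theta=0,\pi$ we have the classical formula
\[
Y_k=\pi^{-1}(\sin\theta)^{-1/2}\cos(\kappa\theta-\tfrac\pi4)+O(k^{-1}).
\]
Combining it with \eqref{wkb} and \eqref{lam}, on the support of $Z$ we obtain
\[
f=\la\,\chi'(\varrho)\,\mathfrak b(\varrho,\theta)\sum_{\pm,\pm}\gamma_{\pm\pm}\,e^{i\la(\pm\Sigma(\varrho)\pm c_j\theta)}+O(N^{1-3\delta}).
\]
Here the $\gamma_{\pm\pm}$ are constants of modulus one, and $\mathfrak b\approx1$ is positive with bounded derivatives.

By \eqref{ray}, on the connected set swept out in $\mathcal C$ by the geodesics with $b\in I_j$, the gradient of $d$ is the negative of the gradient of one of the four phases. For that term the integrand in $\int Zf$ has constant argument, so its integral has modulus $\gtrsim Nj^{-2}$. In the other three terms the total phase has gradient $\gtrsim1$, and one integration by parts bounds them by $O(j^4)$. Since $N^\delta\ge2^j$, we get $|\int Zf|\gtrsim Nj^{-2}$.

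The weight in \eqref{flux} does not depend on $k$, and its integral is $O(\log N)=O(j^2)$. Summing over $k$, we find a point $y\in M$ with
\begin{equation}\label{big}
\frac1{\#\mathcal K}\sum_{k\in\mathcal K}|u_k(y)|\gtrsim Nj^{-8}\ge N^{1-\delta}.
\end{equation}

It remains to pass to eigenfunctions. Let
\[
Z_k=\sum_{|\la_i^2-E_k|\le N^{7\delta}}|e_i(y)|^2 .
\]
The local Weyl bound $\sum_{\la_i\in[n,n+1]}|e_i(y)|^2\lesssim(1+n)^2$ (see \cite{So}) implies
\[
\sum_{|\la_i^2-E_k|>N^{7\delta}}\frac{|e_i(y)|^2}{|\la_i^2-E_k|^2}\lesssim N^{2-14\delta}.
\]
By \eqref{uk} and the Cauchy--Schwarz inequality, $|u_k(y)|\lesssim N^\delta Z_k^{1/2}+N^{1-2\delta}$. Together with \eqref{big} this gives
\[
\sum_{k\in\mathcal K}Z_k\gtrsim N^{2-4\delta}\,\#\mathcal K\gtrsim N^{3-6\delta}.
\]
By \eqref{Ek} the numbers $E_k$ lie in $\Omega\Z$, are $O(N^2)$, and are separated by $\gtrsim N$. So the spectral windows are disjoint, and \eqref{R} holds with $\epsilon_j=7\delta_j$. This proves Theorem~\ref{geom}, and completes the proof of Theorem~\ref{main}. \qed

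\section{Uniqueness above the Threshold}

We finish with the proof of Proposition~\ref{uniq}, which follows \cite{BGT04}. Choose $r>p-1$ with $s>\frac32-\frac1r$. By \eqref{bgt} and Bernstein's inequality,
\[
\|e^{it\Delta_g}f\|_{L^r_tL^\infty_x(M\times[0,1])}\lesssim\|f\|_{H^s}.
\]
Let $u$ be an $H^s$ solution. For $0<\tau<T\le1$ put $X=\|u\|_{L^r_tL^\infty_x(M\times[\tau,T])}$, which is finite. Duhamel's formula from time $\tau$ and the Moser estimate give
\[
X\le C\bigl(1+T^{1-(p-1)/r}X^{p-1}\bigr),
\]
where $C$ depends only on $\sup_t\|u\|_{H^s}$ and $\|F\|_{L^1_tH^s_x}$. By continuity in $T$, we have $X\le2C$ for small $T$, uniformly in $\tau$. Hence $u\in L^{p-1}([0,1];L^\infty)$. If $v$ is a second solution, then for $t>0$
\[
\tfrac d{dt}\|u-v\|_{L^2}^2\lesssim\bigl(\|u\|_\infty^{p-1}+\|v\|_\infty^{p-1}\bigr)\|u-v\|_{L^2}^2 ,
\]
and Gr\"onwall's inequality shows that $u=v$. \qed

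\end{document}
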